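# The Optimal Regret of Linear-Oracle Methods for Linear Bandits Is $d^{5/4}\sqrt T$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a $d$-dimensional stochastic linear bandit with adaptively chosen action sets, optimism attains the minimax regret $\tilde O(d\sqrt T)$, but it must maximize a convex function over each set. For methods that only maximize linear functions, such as Thompson sampling, the known bound is $\tilde O(d^{3/2}\sqrt T)$. We show that the optimal exponent for such methods lies strictly between these two. For $T\ge d^3$, every randomized method with $Q$ linear-oracle calls per round has expected regret $\Omega(d^{5/4}\sqrt T/\log^{1/4}(QT))$ on some instance. A variant of Thompson sampling that tests its estimate on earlier action sets attains $O(d^{5/4}\sqrt T\log^3T)$ with polynomially many calls. This settles, in the oracle model, the question of Agrawal and Goyal whether an efficient method can attain the minimax regret. We also determine the optimal order in two neighboring models, up to logarithmic factors. It is $d^{3/2}\sqrt T$ for methods that query only the current set, and $d\sqrt T$ when the sets are fixed in advance.

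## 1 Introduction

We study linear bandits with changing action sets. In round $t=1,\dots,T$ an adversary who has seen the past selects a set $A_t\subseteq\mathbb R^d$. A method plays $a_t\in A_t$ and receives the reward $\langle\theta,a_t\rangle$ plus noise, for an unknown vector $\theta$. The sets may be infinite. They are accessed through a *linear maximization oracle* (LMO), which maps a direction $q$ to a maximizer of $\langle q,\cdot\rangle$.

The minimax regret is $\tilde\Theta(d\sqrt T)$ [Dani et al., 2008; Abbasi-Yadkori et al., 2011]. The optimistic methods that attain it maximize a linear function plus a norm, which can be NP-hard even when linear maximization is easy. With an LMO, the regret $\tilde O(d^{3/2}\sqrt T)$ is attained by polyhedral confidence sets [Dani et al., 2008], by Thompson sampling [Agrawal and Goyal, 2013; Abeille and Lazaric, 2017], and by barycentric spanners [Zhu et al., 2022].

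Agrawal and Goyal [2013] left open whether a computationally efficient method attains $\tilde O(d\sqrt T)$ on large or infinite action sets. Hamidi and Bayati [2020] showed that Thompson sampling itself needs the inflated variance that causes the extra factor $\sqrt d$. For general LMO methods we know of no earlier improvement on either $d\sqrt T$ or $d^{3/2}\sqrt T$.

**Main result.** For LMO methods the answer is negative, but half of the gap in the exponent can be recovered. Every method with polynomially many calls has regret $\tilde\Omega(d^{5/4}\sqrt T)$, whatever else it computes (Theorem 3.1). *Audited Thompson sampling* (Definition 3.2) attains $\tilde O(d^{5/4}\sqrt T)$ with polynomially many calls (Theorem 3.3). Oracle efficiency therefore costs a factor $d^{1/4}$, up to logarithms (Corollary 3.4).

The lower bound adapts an idea that Pokutta [2026] used for offline optimization over smooth sets. A hard set is built from a known ball and hidden vertices. The method can simulate the ball, so the oracle tells it only about the vertices that it reveals, one at a time. The posterior of the hidden part then stays explicit, and a feasible output cannot profit from an unrevealed vertex.

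In a bandit problem the rewards also carry information, and they eventually reveal any fixed good vertex. We therefore renew the vertex in phases and give it correlation $\alpha$ with the current estimation error. A revealed vertex gives away a fraction $\alpha^2$ of the squared error, so the adversary can afford $\alpha^{-2}$ phases. What the method learns during one phase has correlation about $\alpha^2$ with the vertex. A ball of radius about $d^{-1/2}$ thus hides the vertex when $\alpha\approx d^{-1/4}$.

**Neighboring models.** Audited Thompson sampling calls the oracles of earlier rounds. This is possible whenever an action set is specified by a context that can be stored. It is also necessary: without such calls the order $d^{3/2}\sqrt T$ of Thompson sampling is optimal (Theorem 3.1 (b)). Both lower bounds need an adaptive adversary. If the sets are fixed in advance, $O(\log^2T)$ calls per round give the minimax order (Theorem 6.1).

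*Table 1. Optimal regret with polynomially many LMO calls, for $T\ge d^3$, up to logarithmic factors.*

| Action sets | Oracles called | Regret | Lower bound | Upper bound |
|---|---|---|---|---|
| adaptive | current and earlier | $d^{5/4}\sqrt T$ | Theorem 3.1 (a) | Theorem 3.3 |
| adaptive | current only | $d^{3/2}\sqrt T$ | Theorem 3.1 (b) | Agrawal and Goyal [2013] |
| fixed in advance | either | $d\sqrt T$ | classical | Theorem 6.1 |

## 2 Setting

We write $B_r$ for the closed Euclidean ball of radius $r$ about $0$ in $\mathbb R^d$, and $\|x\|_W^2=x^\top Wx$. The letter $g$ denotes a standard Gaussian vector, and $\gamma$ its law. Since $\mathbb Ee^{\|g\|^2/4}=2^{d/2}$,
$$\Pr[\|g\|^2>x]\le2^{d/2}e^{-x/4}.\tag{1}$$
A random vector or scalar $X$ is *sub-Gaussian* if $\mathbb Ee^{\langle v,X\rangle}\le e^{\|v\|^2/2}$ for all $v$.

**Definition 2.1 (Instances).** An instance has a parameter $\theta\in B_1$. In round $t$ the adversary selects a nonempty compact set $A_t\subseteq B_1$ and an LMO of it. These may depend on $\theta$ and on the earlier rounds. The method plays $a_t\in A_t$ and observes $y_t=\langle\theta,a_t\rangle+\xi_t$, where $\xi_t$ is sub-Gaussian conditionally on everything that precedes it. With $h_t(q)=\max_{a\in A_t}\langle q,a\rangle$, the regret is
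$$R_T=\sum_{t=1}^T\bigl(h_t(\theta)-\langle\theta,a_t\rangle\bigr).$$
The instance is *oblivious* if the sets and oracles are fixed in advance, and the $\xi_t$ are independent of each other and of the method's randomness.

**Definition 2.2 (Methods).** A *method with $Q$ calls per round* knows $d$ and $T$. In round $t$ it makes at most $Q$ calls to the LMOs of $A_1,\dots,A_t$ and then plays an action. Its queries and actions are arbitrary measurable functions of a private random seed $\omega$ and of the answers and rewards received so far. On every instance its actions must be feasible almost surely. The method is *non-revisiting* if in round $t$ it calls only the LMO of $A_t$.

We use two known tools. The first is the method of mixtures, as in Abbasi-Yadkori et al. [2011].

**Lemma 2.3 (Mixtures).** Let $\xi_1,\dots,\xi_n$ be conditionally sub-Gaussian, and let $x_t\in\mathbb R^d$ be determined before $\xi_t$. Fix $W\succ0$ and $z\in\mathbb R^d$. Put $U=\sum_tx_tx_t^\top$ and
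$$Z=\max_v\Bigl\{\sum_t\bigl(2\xi_t\langle x_t,v\rangle-\langle x_t,v\rangle^2\bigr)-\|v-z\|_W^2\Bigr\}.$$
Then $\mathbb E\bigl[e^{Z/2}\sqrt{\det W/\det(W+U)}\bigr]\le1$.

*Proof.* For fixed $v$, the exponential of half the sum has mean at most $1$. Integrate it over $v\sim N(z,W^{-1})$. The exponent in this integral is a quadratic with Hessian $-(W+U)$ and maximum $Z/2$. So the integral equals the expression in brackets. ∎

The second tool is Talagrand's comparison theorem [Vershynin, 2018, Theorems 8.5.5 and 8.6.1]. There is an absolute constant $C$ such that, for sub-Gaussian $X$, a set $S$ with $0\in S\subseteq B_r$, and $\lambda\ge1$,
$$\sup_{v\in S}\langle v,X\rangle\le C\Bigl(\mathbb E\sup_{v\in S}\langle v,g\rangle+r\sqrt\lambda\Bigr)\quad\text{with probability at least }1-e^{-\lambda}.\tag{2}$$

**Lemma 2.4 (Sets of large Gaussian measure).** There is an absolute constant $C_0\ge2$ such that every closed symmetric convex set $G$ with $\gamma(G)\ge1/2$ satisfies:

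1. $B_{1/2}\subseteq G$;
2. $\Pr[X\notin C_0\sqrt\lambda\,G]\le e^{-\lambda}$ for every sub-Gaussian $X$ and $\lambda\ge1$.

*Proof.* If $G$ missed a point of $B_{1/2}$, it would lie in a symmetric slab of half-width $1/2$. Such a slab has measure below $1/2$, which proves the first claim.

The gauge $p$ of $G$ is therefore the support function of the polar set $G^\circ\subseteq B_2$. It is $2$-Lipschitz, so $\operatorname{Var}p(g)\le4$ by the Gaussian Poincaré inequality. As $p(g)$ has a median at most $1$, we get $\mathbb Ep(g)\le3$. Now apply (2) with $S=G^\circ$. ∎

## 3 Main results

**Theorem 3.1 (Lower bounds).** Put $\Lambda=\log((Q+1)T^2)$, and let $d\ge10^6\Lambda$ and $T\ge d^3$. Consider a method with $Q$ calls per round.

(a) On some instance with convex action sets and standard Gaussian noise,
$$\mathbb ER_T\ge\frac{d^{5/4}\sqrt T}{50\,\Lambda^{1/4}}.$$

(b) If the method is non-revisiting, then on some such instance
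$$\mathbb ER_T\ge\frac{d^{3/2}\sqrt T}{50\,\Lambda^{1/2}}.$$

In both cases the adversary observes only the earlier actions and rewards.

In particular, if $T\ge d^3$ is polynomial in $d$, then regret $\tilde O(d\sqrt T)$ requires $\exp(\tilde\Omega(d))$ calls. The proof is in Section 4.

The matching method rests on the following observation. The adversary can align $A_i$ with the noise before round $i$, but not with later noise. An estimate built from rounds $i,i+1,\dots$ is thus accurate on $A_i$ at the scale of a Gaussian width, which an LMO can measure. The method forces its current estimate to agree with all of these later estimates. It can then inflate its Gaussian perturbations by $d^{1/4}$, where Thompson sampling uses $d^{1/2}$.

For $T\ge2$ put
$$L=\log(1+T),\quad J=\lceil\log_2T\rceil,\quad\lambda=4L,\quad m=\lceil2\lambda\rceil,\quad\tau=C_0\sqrt\lambda,\quad\beta=1+2dL+2\lambda,$$
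$$\eta=\sqrt d,\quad\nu=\eta/T,\quad\varepsilon=d^{5/4}/\sqrt T,\quad\mathcal S=\{\pm1,\pm2,\pm4,\dots,\pm2^J\}.$$
If $T<2d^{5/2}$, playing arbitrary oracle answers gives $R_T\le2T\le3d^{5/4}\sqrt T$. So in defining and analyzing the method we assume $T\ge2d^{5/2}$. Then $\nu\le1/2$ and $\varepsilon\le1$.

Starting from $V_1=H_1=I$, the actions determine
$$V_{t+1}=V_t+a_ta_t^\top,\qquad W_t=V_t+\eta a_ta_t^\top,\qquad N_t=W_t^{-1}V_t,\qquad k_t=\eta W_t^{-1}a_t,$$
$$H_{t+1}=N_t^\top\bigl((1-\nu)H_t+\eta a_ta_t^\top\bigr)N_t.$$
For $i\le l$ let $M_{i,l}=N_iN_{i+1}\cdots N_{l-1}$, with $M_{i,i}=I$. Define the *loss* and the *residuals* of a vector $c$ by
$$F_t(c)=\|c\|^2+\sum_{i<t}(y_i-\langle a_i,c\rangle)^2,\qquad r_{i,l}(c)=\sum_{t=i}^{l-1}M_{i,t}k_t\,(y_t-\langle a_t,c\rangle).$$
The weights $M_{i,t}k_t$ are a preconditioned form of the decorrelating weights of Deshpande et al. [2018].

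**Definition 3.2 (Audited Thompson sampling).** The method maintains a polyhedron $\mathcal P$, initially $\mathbb R^d$, and stores a convex set $G_i$ for each past round $i$. Round $t$ has two steps.

1. *Audit.* Let $c$ minimize $F_t$ on $\mathcal P$. While some pair $i<l\le t$ has $r_{i,l}(c)\notin2\tau G_i$:
   - find a halfspace $\{x:\langle f,x\rangle\le b\}\supseteq G_i$ with $\langle f,r_{i,l}(c)\rangle>2\tau b$;
   - add the *cut* $\langle f,r_{i,l}(\cdot)\rangle\le\tau b$ to $\mathcal P$, and recompute $c$.

   As a safeguard, leave the loop after more than $\beta$ cuts in this round, or instead of adding a cut that would empty $\mathcal P$. Put $c_t=c$.

2. *Play.* Draw a set $X_t$ of $m$ independent samples from $N(0,\eta H_t^{-1})$. Call the LMO of $A_t$ with $c_t+sx$ for all $x\in X_t$ and $s\in\mathcal S$. Put
$$u_t=\max_{x\in X_t,\ s\in\mathcal S}\bigl(h_t(c_t+sx)-\varepsilon s^2\bigr),$$
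and play the answer to a maximizing query. Store $c_t$ and $u_t$, which define
$$G_t=\{x:h_t(c_t+sx)\le u_t+\varepsilon s^2\text{ for all }s\in\mathcal S\}.$$

The set $G_t$ is closed, symmetric and convex, and it contains $X_t$. It is the intersection of the halfspaces
$$s\langle a,x\rangle\le u_t+\varepsilon s^2-\langle a,c_t\rangle,\qquad a\in A_t,\ s\in\mathcal S.$$
So $|\mathcal S|$ calls to the LMO of $A_t$ either confirm $x\in G_t$ or return a violated halfspace. This implements the audit.

**Theorem 3.3 (Upper bound).** Audited Thompson sampling makes $O(dT^2\log^2T)$ LMO calls and solves $O(d\log T)$ convex quadratic programs of polynomial size per round. On every instance,
$$\mathbb ER_T=O\bigl(d^{5/4}\sqrt T\log^3T\bigr).$$

The proof is in Section 5. Together, the two theorems determine the exponent.

**Corollary 3.4 (Optimal order).** Fix $k\ge3$, and let $T\ge d^3$ exceed an absolute constant. The minimax expected regret of methods with $T^k$ calls per round lies between $c_kd^{5/4}\sqrt T/\log^{1/4}T$ and $Cd^{5/4}\sqrt T\log^3T$. Here $c_k>0$ depends only on $k$, and $C$ is absolute.

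*Proof.* Only the lower bound for $d<10^6\Lambda$ remains. In that range $d^{5/4}\Lambda^{-1/4}\le32d$. The claim then follows from the bound $\mathbb ER_T\ge d\sqrt T/(16\sqrt3)$, which holds for every method on the action set $B_1$ and some $\theta$ with $\|\theta\|^2=d^2/(48T)$ [Lattimore and Szepesvári, 2020, Theorem 24.2]. ∎

## 4 Hard sets and hidden vertices

We first prove Theorem 3.1 (a). Put
$$\rho=3\sqrt{\Lambda/d},\qquad\sigma=\frac d{3\sqrt{\Lambda T}},\qquad\alpha=(\Lambda/d)^{1/4},\qquad n=\lceil\alpha^2T\rceil.$$
Then $T\sigma^2\rho^2=d$. Split the rounds into consecutive phases of length $n$, the last one possibly shorter. Let $t_j$ be the first round of phase $j$, and $j(t)$ the phase of round $t$. Every phase satisfies $(j-1)\alpha^2\le1$.

**Definition 4.1 (Hard sets).** Let $\vartheta,\zeta_1,\zeta_2,\dots$ be independent standard Gaussian vectors. Put $\theta=\sigma\vartheta$ and $w_j=\alpha\vartheta+\zeta_j$. The noises $\xi_t$ are independent standard Gaussians. For a round $t$ of phase $j$ let
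$$P_t=\bigl(1+(j-1)\alpha^2\bigr)I+\sigma^2\sum_{i<t}a_ia_i^\top,\qquad\mu_t=P_t^{-1}\Bigl(\sigma\sum_{i<t}y_ia_i+\alpha\sum_{k<j}w_k\Bigr).$$
Throughout phase $j$ the action set is
$$C_j=\operatorname{conv}\bigl(B_\rho\cup\{\bar v_j\}\bigr),\qquad\text{where}\quad v_j=w_j-\alpha\mu_{t_j},\quad\bar v_j=\frac{v_j}{\max\{2\sqrt d,\|v_j\|\}}.$$
A vector $q\ne0$ *exposes* the vertex if $\langle q,\bar v_j\rangle\ge\rho\|q\|$. The LMO returns $\bar v_j$ for such $q$, the point $\rho q/\|q\|$ for all other $q\ne0$, and $0$ for $q=0$.

For fixed $\vartheta$ and $(\zeta_j)$ with $\|\theta\|\le1$, this is an instance in the sense of Definition 2.1.

We compare the true run with a *simulated run* that uses the same random variables and differs in two ways:

- Calls to the set of the current phase are answered by the LMO of $B_\rho$.
- The action proposed by the method is projected onto $B_\rho$ before it is played.

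Calls to the sets of completed phases are answered truthfully. In the simulated run, for $t$ in phase $j$, let $\mathcal H_t$ be generated by $\omega$, $y_1,\dots,y_{t-1}$ and $w_1,\dots,w_{j-1}$. It determines the sets of the completed phases. Hence it determines all queries of round $t$, the proposed action, and $a_t$.

**Lemma 4.2 (The posterior).** In the simulated run, let $t$ lie in phase $j$.

1. Given $\mathcal H_t$, the vectors $\vartheta$ and $\zeta_j$ are independent, with laws $N(\mu_t,P_t^{-1})$ and $N(0,I)$.
2. $P_t\succeq I$ and $\operatorname{tr}P_t^{-1}\ge d/3$.
3. With probability at least $1-e^{-\Lambda}$, we have $\alpha^2\|\mu_t-\mu_{t_j}\|^2\le6\Lambda$.

*Proof.* Each action is a function of $\omega$ and of earlier observations. So the posterior density of $\vartheta$ is proportional to
$$\exp\Bigl(-\tfrac12\|\vartheta\|^2-\tfrac12\sum_{i<t}(y_i-\sigma\langle a_i,\vartheta\rangle)^2-\tfrac12\sum_{k<j}\|w_k-\alpha\vartheta\|^2\Bigr).$$
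No observation so far involves $\zeta_j$. Completing the square gives part 1.

For part 2, note that $\operatorname{tr}P_t\le2d+T\sigma^2\rho^2=3d$ and $\operatorname{tr}P_t^{-1}\ge d^2/\operatorname{tr}P_t$.

For part 3 let $t_j\le i<t$. The Sherman–Morrison formula gives $\mu_{i+1}-\mu_i=e_ix_i$ and $x_ix_i^\top=P_i^{-1}-P_{i+1}^{-1}$, where
$$x_i=\frac{\sigma P_i^{-1}a_i}{(1+\sigma^2a_i^\top P_i^{-1}a_i)^{1/2}},\qquad e_i=\frac{y_i-\sigma\langle a_i,\mu_i\rangle}{(1+\sigma^2a_i^\top P_i^{-1}a_i)^{1/2}}.$$
By part 1, $e_i$ is standard Gaussian given $\mathcal H_i$. The matrix $U=\sum_{t_j\le i<t}x_ix_i^\top$ satisfies $U\preceq I$ by telescoping, and $\operatorname{tr}U\le(n-1)\sigma^2\rho^2\le\alpha^2d$.

Apply Lemma 2.3 with $W=I$ and $z=0$. There
$$Z=\|\mu_t-\mu_{t_j}\|^2_{(I+U)^{-1}}\ge\tfrac12\|\mu_t-\mu_{t_j}\|^2.$$
By Markov's inequality, $Z\le\log\det(I+U)+2\Lambda\le\alpha^2d+2\Lambda$ with probability at least $1-e^{-\Lambda}$. In that case $\alpha^2\|\mu_t-\mu_{t_j}\|^2\le2\alpha^4d+4\alpha^2\Lambda\le6\Lambda$. ∎

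Let $E$ be the event that, in the simulated run:

- $\|\vartheta\|^2\le2d$, and $\|v_j\|\le2\sqrt d$ for every phase $j$;
- no query and no proposed action exposes the vertex of the phase in which it is made.

**Lemma 4.3 (The current vertex stays hidden).** We have $\Pr[E]\ge1-3/T$. On $E$ we have $\|\theta\|\le1$, and the true and simulated runs coincide almost surely.

*Proof.* Given $\mathcal H_{t_j}$, the vector $v_j=\alpha(\vartheta-\mu_{t_j})+\zeta_j$ is a centered Gaussian with covariance at most $2I$. By (1), each of the at most $T+1$ norm conditions fails with probability at most $e^{-d/8}\le T^{-4}$. Together they fail with probability at most $1/T$.

Let $q$ be a nonzero query or proposed action of round $t$ in phase $j$, scaled to unit length. Then
$$\langle q,v_j\rangle=\alpha\langle q,\mu_t-\mu_{t_j}\rangle+\langle q,\alpha(\vartheta-\mu_t)+\zeta_j\rangle.$$
By Lemma 4.2, the first term is at most $\sqrt{6\Lambda}$ in all rounds, except with probability $Te^{-\Lambda}\le1/T$. Given $\mathcal H_t$, the second term is a centered Gaussian of variance at most $2$. It exceeds $2\sqrt\Lambda$ with probability at most $e^{-\Lambda}$. There are at most $(Q+1)T$ vectors $q$, so these events have total probability at most $1/T$.

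Outside the exceptional events, $\langle q,v_j\rangle<6\sqrt\Lambda=2\sqrt d\,\rho$, so $q$ does not expose the vertex. This proves the probability bound.

On $E$ we have $\|\theta\|\le\sigma\sqrt{2d}\le1$, because $T\ge d^3$. The true run then takes place on a valid instance, so its actions are feasible. Suppose that the two runs agree up to some moment. The next query receives the same answer in both, as it does not expose the current vertex. If the method instead proposes an action $a$, then $a\in C_j$, and so
$$\|a\|^2\le\max_{z\in C_j}\langle a,z\rangle=\rho\|a\|.$$
Thus $a\in B_\rho$, and the projection leaves it unchanged. The runs agree by induction. ∎

*Proof of Theorem 3.1 (a).* In the simulated run put
$$Y=\sigma\sum_{t=1}^T\Bigl(\frac{\langle v_{j(t)},\vartheta\rangle}{2\sqrt d}-\rho\|\vartheta\|\Bigr).$$
On $E$ the true run plays in $B_\rho$, while $v_j/(2\sqrt d)$ is available in phase $j$. So $R_T\ge Y$ on $E$.

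By Lemma 4.2, $\mathbb E\langle v_j,\vartheta\rangle=\alpha\,\mathbb E\operatorname{tr}P_{t_j}^{-1}\ge\alpha d/3$. Hence
$$\mathbb EY\ge T\sigma\sqrt d\,(\alpha/6-\rho).$$
Also $\mathbb E\|\vartheta\|^4\le3d^2$ and $\mathbb E\|v_j\|^4\le12d^2$. The Minkowski and Cauchy–Schwarz inequalities therefore give $(\mathbb EY^2)^{1/2}\le3T\sigma\sqrt d$. As the regret is nonnegative,
$$\mathbb E\bigl[R_T\mathbf 1_{\|\theta\|\le1}\bigr]\ge\mathbb E[Y\mathbf 1_E]\ge T\sigma\sqrt d\,\bigl(\alpha/6-\rho-3\sqrt{3/T}\bigr).$$

The assumptions give $\rho\le0.095\alpha$ and $3\sqrt{3/T}\le0.001\alpha$. So the right side is at least
$$0.06\,\alpha T\sigma\sqrt d=\frac{\alpha\,d^{3/2}\sqrt T}{50\sqrt\Lambda}.\tag{3}$$
Some fixed $\vartheta$ and $(\zeta_j)$ with $\|\theta\|\le1$ attain this average. Substituting $\alpha$ proves (a). ∎

*Proof of Theorem 3.1 (b).* Keep $\rho$ and $\sigma$, and take $\alpha=1$ and $n=1$. A non-revisiting method never calls the set of a completed phase. We may therefore drop the $w_k$ from $\mathcal H_t$ and use
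$$P_t=I+\sigma^2\sum_{i<t}a_ia_i^\top,\qquad\mu_t=\sigma P_t^{-1}\sum_{i<t}y_ia_i$$
in Definition 4.1. Parts 1 and 2 of Lemma 4.2 hold with the same proof. Part 3 is trivial, since $t=t_j$. Lemma 4.3 and the argument for (a) are unchanged, and (3) with $\alpha=1$ is the claim. ∎

**Remark 4.4 (Other oracles).** Theorem 3.1 remains true if some calls are membership or Euclidean projection queries. Indeed, if $x$ does not expose the vertex, then $x$ has the same projection onto $C_j$ as onto $B_\rho$.

## 5 Auditing earlier sets: the upper bound

We now prove Theorem 3.3. Since $I-N_t=k_ta_t^\top$, telescoping gives $I-M_{i,l}=\sum_{t=i}^{l-1}M_{i,t}k_ta_t^\top$. Therefore
$$r_{i,l}(c)-r_{i,l}(c')=(I-M_{i,l})(c'-c).\tag{4}$$
If two estimates pass the audits and differ by $z$, then (4) controls $(I-M_{i,l})z$. The matrices $H_t$ are designed so that the remainder $M_{i,l}z$ is small for most $i$.

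**Lemma 5.1 (The matrices).** For every sequence of actions in $B_1$, all $i\le l$, and all $z\in\mathbb R^d$:

1. $0\prec H_t\preceq V_t$ for all $t$, and $\|M_{i,l}z\|_{V_i}\le\|z\|_{V_l}$.
2. $\nu\sum_{t=1}^l\|M_{t,l}z\|_{H_t}^2\le\|z\|_{V_l}^2$.
3. $\sum_{t=i}^{l-1}M_{i,t}k_tk_t^\top M_{i,t}^\top\preceq\eta V_i^{-1}\preceq\eta H_i^{-1}$.
4. The numbers $\delta_t=\eta\|a_t\|^2_{H_t^{-1}}$ satisfy $\sum_{t=1}^T\min\{1,\delta_t\}\le10\eta dL$.

*Proof.* We have
$$N_t^\top V_tN_t\preceq N_t^\top W_tN_t=V_tW_t^{-1}V_t\preceq V_t\preceq V_{t+1}.$$
This gives the second claim of part 1, and also
$$V_{t+1}-H_{t+1}\succeq N_t^\top(V_t-H_t+\nu H_t)N_t.\tag{5}$$
As $N_t$ is invertible, induction gives $0\prec H_t\preceq V_t$.

For part 2 put $z_t=M_{t,l}z$, so that $z_t=N_tz_{t+1}$. By (5),
$$\|z_{t+1}\|^2_{V_{t+1}-H_{t+1}}\ge\|z_t\|^2_{V_t-H_t}+\nu\|z_t\|_{H_t}^2.$$
Summing gives $\nu\sum_{t<l}\|z_t\|^2_{H_t}\le\|z\|^2_{V_l-H_l}$. Add $\nu\|z\|^2_{H_l}\le\|z\|^2_{H_l}$.

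For part 3, note that $\eta^{-1}k_tk_t^\top+N_tV_t^{-1}N_t^\top=W_t^{-1}\preceq V_t^{-1}$. Hence
$$k_tk_t^\top\preceq\eta\bigl(V_t^{-1}-N_tV_{t+1}^{-1}N_t^\top\bigr).$$
After multiplication by $M_{i,t}$ on the left and $M_{i,t}^\top$ on the right, the sum telescopes.

For part 4, we have $\det N_t=(1+\eta\|a_t\|^2_{V_t^{-1}})^{-1}$ and
$$\det H_{t+1}\ge(\det N_t)^2(1-\nu)^d(1+\delta_t)\det H_t.$$
Moreover $\log(1+\eta x)\le\eta\log(1+x)$ for $x\ge0$, and
$$\sum_t\log\bigl(1+\|a_t\|^2_{V_t^{-1}}\bigr)=\log\det V_{T+1}\le dL.$$
Using $H_{T+1}\preceq V_{T+1}$ and $-\log(1-\nu)\le2\nu$, we obtain
$$\sum_t\log(1+\delta_t)\le dL+2\eta dL+2\eta d\le5\eta dL.$$
Finally, $\min\{1,x\}\le2\log(1+x)$. ∎

Let $p_t$ be the gauge of $G_t$, and put $G_t'=\eta^{-1/2}H_t^{1/2}G_t$. For $l\le l'$ define
$$Z_{l,l'}=\max_c\Bigl\{\sum_{t=l}^{l'-1}\bigl(\xi_t^2-(y_t-\langle a_t,c\rangle)^2\bigr)-\tfrac12\|c-c_l\|_{V_l}^2\Bigr\}.$$
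For $0\le j\le J$ let $\pi_j(t)=\min\{T,2^j\lceil t/2^j\rceil\}$, and let $\mathcal T_j=\{\pi_j(t):1\le t\le T\}$ be the corresponding dyadic grid.

**Lemma 5.2 (The good event).** With probability $1-O(T^{-2})$, all of the following hold.

1. $\gamma(G'_t)\ge1/2$ for every $t$. In particular $p_t$ is a seminorm, and $p_t(x)\le2\eta^{-1/2}\|x\|_{H_t}$.
2. $\|x\|_{H_t}^2\le2\eta\beta$ for every $t$ and $x\in X_t$.
3. $p_i(r_{i,l}(\theta))\le\tau$ for all $i\le l\le T$.
4. $\sum_{r=1}^kZ_{l_{r-1},l_r}\le\beta-1$ whenever $1=l_0<\dots<l_k$ enumerates one of the sets $\{1,t\}$ with $t\le T$, or $\{1\}\cup\mathcal T_j$ with $j\le J$.

*Proof.* There are $O(T^2)$ conditions. We show that each contributes failure probability at most $e^{-\lambda}\le T^{-4}$.

For part 1, condition on everything before $X_t$ is drawn, and put
$$\phi(x)=\max_{s\in\mathcal S}\bigl(h_t(c_t+sx)-\varepsilon s^2\bigr).$$
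Then $G_t=\{\phi\le u_t\}$, and $u_t$ is the maximum of $m$ independent values of $\phi$. It is below the smallest median of these values' common law with probability at most $2^{-m}\le e^{-\lambda}$. Otherwise $\gamma(G'_t)\ge1/2$, and Lemma 2.4 gives the bound on $p_t$.

Part 2 follows from (1).

For part 3, condition on everything before $\xi_i$. This fixes $G_i$ and $H_i$, and we may assume that $\gamma(G_i')\ge1/2$. We have $r_{i,l}(\theta)=\sum_{t=i}^{l-1}M_{i,t}k_t\xi_t$, and each weight is determined before its noise. So for every $v$,
$$\mathbb E\exp\Bigl(\langle v,r_{i,l}(\theta)\rangle-\tfrac12\sum_t\langle v,M_{i,t}k_t\rangle^2\Bigr)\le1.$$
By Lemma 5.1 (3), the sum is at most $\eta\|v\|^2_{H_i^{-1}}$. Hence $\eta^{-1/2}H_i^{1/2}r_{i,l}(\theta)$ is sub-Gaussian, and Lemma 2.4 applies with $G=G_i'$.

For part 4, apply Lemma 2.3 to the rounds $l,\dots,l'-1$, conditionally on everything before $\xi_l$. Take $v=c-\theta$, $z=c_l-\theta$ and $W=V_l/2$. With $U=V_{l'}-V_l$, the inequality $1+2x\le(1+x)^2$ gives
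$$\frac{\det(W+U)}{\det W}\le\Bigl(\frac{\det V_{l'}}{\det V_l}\Bigr)^2.$$
So $e^{Z_{l,l'}/2}\det V_l/\det V_{l'}$ has conditional mean at most $1$. Multiply these factors along the chain and apply Markov's inequality. With probability at least $1-e^{-\lambda}$,
$$\sum_rZ_{l_{r-1},l_r}\le2\log\det V_{l_k}+2\lambda\le\beta-1.\qquad∎$$

**Lemma 5.3 (The audits).** On the good event the safeguard is never used, and $\theta\in\mathcal P$ at all times. For every $t$,
$$\|c_t-\theta\|_{V_t}^2\le\beta\qquad\text{and}\qquad p_i(r_{i,l}(c_t))\le2\tau\quad\text{for all }i\le l\le t.$$

*Proof.* By Lemma 5.2 (3), $\theta$ satisfies every cut. Since $F_t$ has Hessian $2V_t$, its minimizer $c$ on $\mathcal P$ satisfies
$$F_t(c')\ge F_t(c)+\|c'-c\|_{V_t}^2\qquad\text{for all }c'\in\mathcal P.\tag{6}$$
As $c_1=0$ and $V_1=I$, Lemma 5.2 (4) gives
$$F_t(\theta)-\min_{\mathbb R^d}F_t\le1+Z_{1,t}\le\beta.\tag{7}$$

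Suppose that a cut for the pair $(i,l)$ changes the minimizer from $c$ to $c'$. Then $\langle f,r_{i,l}(c)-r_{i,l}(c')\rangle>\tau b$, so this difference of residuals lies outside $\tau G_i$. By (4), Lemma 5.2 (1) and Lemma 5.1 (1),
$$4\le\tau<p_i\bigl((I-M_{i,l})(c'-c)\bigr)\le2\|(I-M_{i,l})(c'-c)\|_{V_i}\le4\|c'-c\|_{V_t}.$$
By (6), each cut therefore raises $\min_{\mathcal P}F_t$ by more than $1$. This minimum never exceeds $F_t(\theta)$, so by (7) a round has at most $\beta$ cuts. Thus the loop ends only when all audits are passed. The case $i=l$ is trivial, since $r_{l,l}=0$.

The bound on $\|c_t-\theta\|_{V_t}$ follows from (6) with $c'=\theta$, and (7). ∎

The audits concern only past sets, whereas the regret concerns the current one. The next lemma closes this gap. It uses the dyadic decomposition from the proof of the Rademacher–Menshov inequality.

**Lemma 5.4 (The error on the current set).** On the good event,
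$$\sum_{t=1}^Tp_t(\theta-c_t)^2\le(J+1)^2\,T\,\bigl(32\tau^2+16\beta/d\bigr).$$

*Proof.* For $l\in\mathcal T_j$ with successor $l^+$ in $\mathcal T_j$, put $z_{j,l}=c_{l^+}-c_l$. For the last grid point put $z_{j,T}=\theta-c_T$.

*Step 1: the increments are square summable.* Let $\Phi_t=F_t(\theta)-F_t(c_t)$, so that $\Phi_1\le1$. For $l<l'$, the point $c_{l'}$ lies in the final polyhedron of round $l$. By (6) and the definition of $Z_{l,l'}$,
$$\Phi_{l'}=F_l(\theta)-F_l(c_{l'})+\sum_{t=l}^{l'-1}\bigl(\xi_t^2-(y_t-\langle a_t,c_{l'}\rangle)^2\bigr)\le\Phi_l-\tfrac12\|c_{l'}-c_l\|_{V_l}^2+Z_{l,l'}.$$
Sum this along $\{1\}\cup\mathcal T_j$. With $\Phi_T\ge\|\theta-c_T\|_{V_T}^2$ and Lemma 5.2 (4), we obtain
$$\sum_{l\in\mathcal T_j}\|z_{j,l}\|_{V_l}^2\le2\beta.\tag{8}$$

*Step 2: one increment.* Let $t\le l$ and $l\in\mathcal T_j$. By Lemmas 5.2 (3) and 5.3, both endpoints of $z_{j,l}$ satisfy $p_t(r_{t,l}(\cdot))\le2\tau$. So (4) gives $p_t((I-M_{t,l})z_{j,l})\le4\tau$. With Lemma 5.2 (1),
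$$p_t(z_{j,l})^2\le32\tau^2+\frac8\eta\|M_{t,l}z_{j,l}\|_{H_t}^2.$$
Take $l=\pi_j(t)$ and sum over $t$. By Lemma 5.1 (2), (8) and $\eta\nu=d/T$,
$$\sum_{t=1}^Tp_t(z_{j,\pi_j(t)})^2\le32\tau^2T+\frac8{\eta\nu}\sum_{l\in\mathcal T_j}\|z_{j,l}\|_{V_l}^2\le T\bigl(32\tau^2+16\beta/d\bigr).$$

*Step 3: chaining.* We have $\pi_0(t)=t$ and $\pi_J(t)=T$. Moreover, $\pi_{j+1}(t)$ is either $\pi_j(t)$ or its successor in $\mathcal T_j$. Hence $\theta-c_t$ is the sum of some of the $J+1$ vectors $z_{j,\pi_j(t)}$. The triangle and Cauchy–Schwarz inequalities give
$$p_t(\theta-c_t)^2\le(J+1)\sum_{j=0}^Jp_t(z_{j,\pi_j(t)})^2.$$
Now sum over $t$ and apply Step 2. ∎

*Proof of Theorem 3.3.* By the safeguard, a round has at most $\beta+2$ passes through the audits. Each pass uses at most $T^2|\mathcal S|$ calls and one quadratic program. Playing uses $m|\mathcal S|$ further calls. This gives the complexity bounds.

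The regret of one round is at most $2$, so the complement of the good event contributes $O(1)$ to $\mathbb ER_T$. On the good event, fix $t$ and write $p=p_t(\theta-c_t)$.

Suppose first that $p\le2^J$. Let $s$ be the smallest positive element of $\mathcal S$ with $s\ge p$. Then $(\theta-c_t)/s\in G_t$, and so
$$h_t(\theta)\le u_t+\varepsilon s^2\le u_t+\varepsilon+4\varepsilon p^2.$$
Let $(x,s')$ be the pair that defines $a_t$. By Lemma 5.2 (2), $\langle a_t,x\rangle^2\le2\beta\delta_t$. Hence
$$u_t=\langle a_t,c_t\rangle+s'\langle a_t,x\rangle-\varepsilon s'^2\le\langle a_t,c_t\rangle+\frac{\beta\delta_t}{2\varepsilon}.$$
By Lemma 5.3 and $H_t\preceq V_t$,
$$\langle a_t,c_t-\theta\rangle\le\sqrt{\beta\delta_t}\le\varepsilon+\frac{\beta\delta_t}{4\varepsilon}.$$
Add the three inequalities. Since the regret of the round is also at most $2\le\beta/\varepsilon$, we get
$$h_t(\theta)-\langle\theta,a_t\rangle\le2\varepsilon+4\varepsilon p^2+\frac\beta\varepsilon\min\{1,\delta_t\}.$$
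This also holds for $p>2^J$, because then $4\varepsilon p^2\ge4\varepsilon T^2\ge2$.

Sum over $t$, using Lemmas 5.4 and 5.1 (4). As $\tau^2=O(L)$, $J=O(L)$ and $\beta=O(dL)$,
$$R_T=O\bigl(\varepsilon TL^3+d^{5/2}L^2/\varepsilon\bigr)=O\bigl(d^{5/4}\sqrt T\,L^3\bigr).\qquad∎$$

## 6 Oblivious action sets

When the sets are fixed in advance, no audits are needed. We combine Lemma 2.4 with the layers of Auer [2002] and Chu et al. [2011], which make an estimate's noise independent of the actions on which it is based. The constants $L,J,\lambda,m,\tau,\beta$ are those of Section 3.

**Theorem 6.1 (Oblivious instances).** For $T\ge2$ there is a non-revisiting method with $O(\log^2T)$ calls per round such that $\mathbb ER_T=O(d\sqrt T\log^2T)$ on every oblivious instance.

*Proof.* *The method.* Each round is stored in at most one of $J$ layers. Layer $j$ has the matrix $U_j=I+\sum a_ia_i^\top$ and the estimate $\hat\theta_j=U_j^{-1}\sum y_ia_i$, where the sums run over its stored rounds. Put $\hat\theta_0=0$, $\epsilon_j=2^{1-j}$ and $\kappa=12(\tau+2)$.

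In round $t$, let $b_j$ be the LMO answer to $\hat\theta_j$, and put
$$\Delta_j(a)=\langle\hat\theta_j,b_j-a\rangle,\qquad\Delta(a)=h_t(\theta)-\langle\theta,a\rangle.$$
For $j=1,\dots,J$ in turn, test whether $m$ fresh vectors $x=\kappa U_j^{-1/2}g$ all lie in
$$K_j=\{x:|\langle x,a-b_{j-1}\rangle|\le\Delta_{j-1}(a)+\epsilon_j\text{ for all }a\in A_t\}.$$
The two calls $\hat\theta_{j-1}\pm x$ decide whether $x\in K_j$ and, if not, return a violating action $a$.

At the first violation, play whichever of $a$ and $b_{j-1}$ has the larger $U_j^{-1}$-norm, and store the round in layer $j$. If every layer passes its test, play $b_J$.

*Independence.* The layer of a round is chosen before its noise is drawn. So the law of the run is unchanged if every layer uses its own independent copy of the noise sequence. The sets are fixed in advance. By induction on $j$ and $t$, the rounds and actions of layer $j$, and all sets $K_j$, are then functions of $\omega$ and of the copies of the layers below $j$. Conditionally on these,
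$$U_j^{1/2}(\hat\theta_j-\theta)=U_j^{-1/2}\sum\xi_ia_i-U_j^{-1/2}\theta$$
is a sub-Gaussian vector plus a vector of norm at most $1$.

Put $K_j'=U_j^{1/2}K_j/\kappa$. If $\gamma(K_j')<1/2$, the layer passes its test with probability at most $2^{-m}$. If $\gamma(K'_j)\ge1/2$, Lemma 2.4 places the displayed vector in $(\tau+2)K_j'$ with probability at least $1-e^{-\lambda}$.

Take a union bound over rounds and layers, and use (1). With probability $1-O(1/T)$, every sampled $g$ has $\|g\|^2\le2\beta$, and every layer that passes its test has $\hat\theta_j-\theta\in K_j/12$. We work on this event.

*Gaps.* We claim that if layers $1,\dots,j$ pass, then all $a\in A_t$ satisfy
$$\Delta(a)\le2\Delta_j(a)+\epsilon_j\qquad\text{and}\qquad\Delta_j(a)\le2\Delta(a)+\epsilon_j.\tag{9}$$
This is clear for $j=0$. Assume it for $j-1$. Then for $a,a'\in A_t$,
$$|\langle\hat\theta_j-\theta,a-a'\rangle|\le\frac{\Delta_{j-1}(a)+\Delta_{j-1}(a')+2\epsilon_j}{12}\le\frac{\Delta(a)+\Delta(a')}6+\frac{\epsilon_j}2.$$
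Choosing $a'$ optimal for $\theta$ gives $\Delta(a)\le\Delta_j(a)+\Delta(a)/6+\epsilon_j/2$. Choosing $a'=b_j$ gives $\Delta_j(a)\le\frac76\Delta(a)-\frac56\Delta(b_j)+\epsilon_j/2$. These imply (9).

*Regret.* A round that passes all layers has regret at most $\epsilon_J\le2/T$. Suppose that a round is stored in layer $j$, with violating pair $(x,a)$. By (9) for $j-1$, both $a$ and $b_{j-1}$ have gap at most
$$2\Delta_{j-1}(a)+2\epsilon_j<2|\langle x,a-b_{j-1}\rangle|\le4\kappa\sqrt{2\beta}\,\|a_t\|_{U_j^{-1}}.$$
Each of these norms is at most $1$. So within one layer their squares sum to at most $2\sum\log(1+\|a_t\|^2_{U_j^{-1}})\le2dL$. The Cauchy–Schwarz inequality gives
$$R_T\le2+4\kappa\sqrt{2\beta}\sqrt{2TJdL}=O(d\sqrt T\,L^2).$$
The exceptional event contributes $O(1)$ to the expectation. ∎

## 7 Comparison and discussion

Efficient methods with regret $\tilde O(d\sqrt T)$ were known under additional structure. Examples are a fixed convex action set [Hazan and Karnin, 2016] and a smooth, strongly convex action set [Abeille et al., 2025]. For independent, identically distributed action sets accessed through an LMO, Hanna et al. [2023] obtain $\tilde O(d^{3/2}\sqrt T)$, and van Erven et al. [2025] obtain $\operatorname{poly}(d)\sqrt T$ even with adversarial losses. Theorem 6.1 gives the minimax order for every fixed sequence of sets. Theorem 3.1 shows that no such result extends to adaptive sequences.

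Lower bounds for full-information online learning with an LMO were recently proved by Weibel et al. [2026] and Aggarwal [2026]. There, the loss in regret disappears once about $T$ calls per round are allowed. The loss in Theorem 3.1 persists for every polynomial number of calls.

Several ingredients come from earlier work. The scheme of Section 4, which simulates the oracle from its known part and the revealed vertices and then uses feasibility, follows Pokutta [2026]. A ball with one hidden spike is a classical obstacle to estimating the radius of a body from an oracle [Brieden et al., 2001]. Gaussian widths were used in place of union bounds for linear bandits by Katz-Samuels et al. [2020] and Wagenmaker et al. [2021]. We use decorrelated residuals because least squares on adaptively chosen actions can lose a factor $\sqrt d$ even in a single fixed direction [Lattimore, 2023]. The new steps are the renewal of the vertex along the posterior error, the audits, and the matrices $H_t$ that make the audits informative about later rounds.

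Some questions remain. Our lower bounds concern oracle access and do not prove hardness for explicitly described sets. They require $T\ge d^3$, and we do not determine the optimal regret for shorter horizons. The audits use many calls, and we do not know whether polylogarithmically many per round suffice for $d^{5/4}\sqrt T$. Finally, our adversary observes the rewards. The optimal exponent against an adversary that observes only the actions is open.
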